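\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\bt}{\mathbf t}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fp}{\mathfrak p}
\newcommand{\cC}{\mathcal C}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\newcommand{\lip}[1]{\|#1\|_{\mathrm{Lip}}}
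\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Jac}{Jac}

\begin{document}
\title[Power savings for translates of diagonal orbits]{Power Savings for Translates of Divergent Diagonal Orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $n$, we prove that translates of a bounded piece of any diagonal orbit in $\SL(n,\R)/\SL(n,\Z)$ equidistribute at a polynomial rate. For divergent orbits this gives the sharp rate in a theorem of Shapira and Zheng and, for regular translates, all lower order terms with a power saving. The main step is a polynomial equidistribution theorem for the flow of a root subgroup. As an application we count, with a power saving, the integral matrices with given distinct integer eigenvalues.
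\end{abstract}
\maketitle

\section{Introduction}
This paper concerns the speed at which translates of a diagonal orbit spread out in the space of lattices. The motivation is arithmetic. By a principle of Duke, Rudnick and Sarnak \cite{DRS}, integral points on a homogeneous variety $G/H$ can be counted once the translates of a closed $H$-orbit in $G/\Gamma$ are understood. A limit theorem gives the leading term of the count, and a rate gives an error term. For matrices with a given separable characteristic polynomial, $H$ is a maximal torus. Its orbit is compact when the polynomial is irreducible and divergent when it splits over $\Q$.

The limits in the compact case were found by Eskin, Mozes and Shah \cite{EMS}. For divergent orbits and $n=2$, Oh and Shah \cite{OS} proved equidistribution after a logarithmic normalization, and Kelmer and Kontorovich \cite{KK} found the second term with a power saving. Shapira and Zheng \cite{SZ} determined the limits for all $n$, and Zhang \cite{Zh1,Zh2} extended their theorem to other tori and to observable subgroups. The proofs for general $n$ rest on Ratner's theorem \cite{Ra} and give no rate.

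\begin{question}
Let $Ax$ be a divergent diagonal orbit in $\SL(n,\R)/\SL(n,\Z)$.
\begin{enumerate}
\item How fast do the normalized translates $gAx$ equidistribute?
\item What lies below the main term, and is the remainder polynomially small?
\end{enumerate}
\end{question}

The obstacle is that Ratner's theorem has been made polynomially effective only in special situations; see \cite{LMW,Ya,LMWY,Lin,LMY,Xi}, and \cite{BH} for random walks. The closest result to ours is due to Sarkar \cite{Sa}. He obtains a polynomial rate for suitably regular translates of compact torus orbits in several groups of rank at most two, including $\SL(3,\R)$. We know of no earlier rate for divergent orbits when $n\ge3$, or for compact orbits when $n\ge4$. We shall obtain both for all $n$, and prove along the way the case of the effective Ratner theorem that is needed.

\section{Basic definitions and results}\label{results}
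\subsection{Polytopes}
Let $n\geq2$, $G=\SL(n,\R)$ and $K=\SO(n)$. Let $A$ be the positive diagonal group, and let $\fg,\fa$ be the Lie algebras of $G,A$. We give $\fa$ the measure $d\bt=dt_1\cdots dt_{n-1}$ and denote its unit ball by $\fa_1$. Let $\Gamma$ be a principal congruence subgroup of $\SL(n,\Z)$, of any level. Put $X=G/\Gamma$ and $x_e=e\Gamma$, and let $m_X$ be the invariant probability measure.

By a theorem of Margulis \cite[Appendix]{TW}, every divergent orbit in $G/\SL(n,\Z)$ has the form $Aq\SL(n,\Z)$ with $q\in\SL(n,\Q)$. For a suitable level it is the image of $Ax_e$ under the covering $g\Gamma\mapsto gq\SL(n,\Z)$. So our results on $Ax_e$ cover all divergent orbits.

All norms on vectors and matrices are Euclidean. For $x\in X$ we choose measurably a representative $\tilde x\in G$ of least norm and put $\hgt(x)=\|\tilde x\|$. We give $X$ the metric coming from a right $G$-invariant, left $K$-invariant Riemannian metric on $G$, and $\lip f$ is the sum of the supremum norm and the Lipschitz constant. The letters $C,c,\kappa$ denote positive constants that may change from line to line. They and the implied constants depend only on $n$ and $\Gamma$ unless otherwise indicated.

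Let $\cI$ be the set of nonempty proper subsets of $[n]=\{1,\dots,n\}$. Write $e_I=\bigwedge_{i\in I}e_i$, $\omega_I(\bt)=\sum_{i\in I}t_i$ and $d_I(g)=\log\|ge_I\|$, with $d_\emptyset=d_{[n]}=0$. Then $d_I(g\exp\bt)=d_I(g)+\omega_I(\bt)$. As in \cite{SZ}, consider the polytope
\[
\Omega_g=\{\bt\in\fa:\ \omega_I(\bt)\ge-d_I(g)\text{ for all }I\in\cI\}.
\]
For distinct $i,j\notin I$ put $\Delta(I;i,j)=d_{I\cup\{i\}}+d_{I\cup\{j\}}-d_I-d_{I\cup\{i,j\}}$. We use three quantities:
\[
D(g)=\min_{I\in\cI}d_I(g),\qquad r(g)=\min_{I\in\cI}\bigl(d_I(g)+d_{I^c}(g)\bigr),\qquad \rho(g)=\min_{I,i,j}\Delta(I;i,j).
\]
They measure the depth of the origin in $\Omega_g$, the width of $\Omega_g$, and its shortest edge.

A \emph{chain} is a totally ordered subset $\cC\subset\cI$, possibly empty. If a vector $d=(d_I)_{I\in\cI}$ has all $\Delta(I;i,j)>0$, then the polytope $\{\omega_I\ge-d_I\}$ has the normal fan of the permutohedron. Its faces correspond to chains, and the volume of the face $\cC$ is a homogeneous polynomial $V_\cC(d)$ of degree $n-1-|\cC|$; see \cite{Ed,Po}. We normalize this volume so that its product with $\prod_{I\in\cC}d\omega_I$ is $d\bt$.

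\subsection{Main results}
The first theorem holds for every point $x$, whether or not its orbit is closed.

\begin{theorem}\label{local}
For all $g\in G$ and $x\in X$, all bounded Lipschitz $f$ on $X$, and all Lipschitz $\phi$ supported in $\fa_1$,
\[
\Bigl|\int_\fa\phi(\bt)f(g\exp(\bt)x)\,d\bt-\int\phi\,d\bt\int f\,dm_X\Bigr|\ll\hgt(x)^Ce^{-\kappa D(g)}\lip\phi\lip f.
\]
\end{theorem}

\begin{corollary}\label{compact}
If $Ax$ is compact, with invariant probability measure $\mu_{Ax}$, then
\[
\int f\,d(g_*\mu_{Ax})=\int f\,dm_X+O_x\bigl(e^{-\kappa r(g)}\lip f\bigr).
\]
\end{corollary}

From now on $\cK$ denotes a compact subset of $X$.

\begin{theorem}\label{rate}
If $f$ is Lipschitz and supported in $\cK$, and $r(g)\ge1$, then
\[
\frac1{\Vol(\Omega_g)}\int_\fa f(g\exp(\bt)x_e)\,d\bt=\int f\,dm_X+O_\cK\Bigl(\frac{\lip f}{r(g)}\Bigr).
\]
The order $1/r(g)$ cannot be improved.
\end{theorem}

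\begin{remark}
The projection onto $g\R^I$ along $g\R^{I^c}$ has norm $O(\|ge_I\|\|ge_{I^c}\|)$. Hence $r(g_k)\to\infty$ whenever $\Ad(g_k)Y\to\infty$ for all nonzero $Y\in\fa$, which is the hypothesis for convergence to $m_X$ in \cite[Theorem 2.4]{SZ}. The other cases of that theorem are reduced in \cite[Section 10]{SZ} to block diagonal translates $g=\diag(g_1,\dots,g_m)$, each block of which satisfies this hypothesis. Applying Theorem \ref{rate} in each block gives the rate $O(1/\min_l r(g_l))$ in those cases, where blocks of size one are ignored.
\end{remark}

The lower order terms come from the faces of $\Omega_g$. For a chain $\cC$, let $P_\cC$ be the group fixing $e_I$ for all $I\in\cC$. Then $\Gamma\cap P_\cC$ is a lattice in $P_\cC$. For $y\in G$ put
\[
f_\cC(y)=\int_{P_\cC/(\Gamma\cap P_\cC)}f(yp\Gamma)\,dp,\qquad
\Phi_\cC=\sum_{\cC'\subset\cC}(-1)^{|\cC\setminus\cC'|}f_{\cC'}\prod_{I\in\cC\setminus\cC'}\chi_I,
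\]
where $dp$ is the invariant probability measure and $\chi_I$ is the indicator of $\{d_I\geq0\}$. Thus $\Phi_\emptyset=f_\emptyset=\int f\,dm_X$. For $s\in\R^\cC$, let $\Phi_\cC(g;s)$ be the value of $\Phi_\cC$ at any point $g\exp\bt$ where $d_I=s_I$ for all $I\in\cC$. We extend $s$ by zero to $\R^\cI$.

\begin{theorem}\label{expansion}
If $f$ is Lipschitz and supported in $\cK$, then for all $g\in G$,
\begin{multline*}
\int_\fa f(g\exp(\bt)x_e)\,d\bt=\sum_{\cC}\int_{\R^\cC}\Phi_\cC(g;s)\,V_\cC\bigl(d(g)-s\bigr)\,ds\\
+O_\cK\bigl(\lip f\,(\log\|g\|)^{n-1}e^{-\kappa\rho(g)}\bigr).
\end{multline*}
The sum is a polynomial in the numbers $d_I(g)$ whose part of top degree is $V_\emptyset(d(g))\int f\,dm_X$. Its coefficients are $O_\cK(\lip f)$ and depend on $g$ only through the unit vectors $ge_I/\|ge_I\|$. If $f$ is $K$-invariant, they do not depend on $g$.
\end{theorem}

Here are three examples, with $f$ taken $K$-invariant and $T\to\infty$. We write $E_{ij}$ for the matrix units and $e$ for the identity.
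\begin{enumerate}
\item For $n=2$ and $g=e+TE_{12}$, the integral is $\log T\int f\,dm_X+c(f)+O(T^{-\kappa})$, as in \cite{KK}.
\item For $g=\exp(T\sum_iE_{i,i+1})$, both $r(g)$ and $\rho(g)$ equal $\log T+O(1)$. The integral is a polynomial in $\log T$ of degree at most $n-1$, up to $O(T^{-\kappa})$.
\item For $n=3$ and $g=e+T(E_{12}+E_{13})$, we have $r(g)=\log T+O(1)$ and $\rho(g)=0$. Theorem \ref{rate} gives the rate $1/\log T$. Theorem \ref{expansion} gives nothing here, since it has content only when all edges of $\Omega_g$ are long.
\end{enumerate}

All of these results are deduced from a theorem on unipotent flows. Put $E=E_{1n}$ and $u(t)=e+tE$. Let $\fg_\Z$ be the lattice of integral matrices in $\fg$. For a rational subspace $\fm\subset\fg$, let $v_\fm$ be the wedge product of a basis of $\fm\cap\fg_\Z$. The group $G$ acts on these vectors through $\Ad$.

\begin{definition}
A family $(g_t)$ in $G$ is \emph{$R$-generic} if $\sup_t\|g_tv_\fm\|\ge R$ for every rational subspace $\fm\ne0,\fg$.
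\end{definition}

\begin{theorem}\label{root}
Let $h\in G$, $T>0$ and $R\ge1$. If $(u(t)h)_{0\le t\le T}$ is $R$-generic, then for all bounded Lipschitz $f$,
\[
\Bigl|\frac1T\int_0^Tf(u(t)h\Gamma)\,dt-\int f\,dm_X\Bigr|\ll R^{-\kappa}\lip f.
\]
\end{theorem}

For $n=2$ this is classical, and for $n=3$ a theorem of this kind is due to Yang \cite{Ya}. For $n\ge4$ it appears to be new. Our proof does not compute $\kappa$.

\subsection{Applications}
Let $V(\Z)$ be the set of integral $n\times n$ matrices with given distinct integer eigenvalues $\alpha_1,\dots,\alpha_n$.

\begin{theorem}\label{count}
There are $\kappa>0$ and a polynomial $P$ of degree $n-1$, depending on the $\alpha_i$, such that
\[
\#\{M\in V(\Z):\|M\|\le T\}=T^{n(n-1)/2}P(\log T)+O_\alpha\bigl(T^{n(n-1)/2-\kappa}\bigr).
\]
\end{theorem}

The leading term is \cite[Theorem 2.10]{SZ}. Leading terms for more general characteristic polynomials are obtained in \cite{Zh1,LSZ}. Power savings were known for $n=2$ (see \cite{KK}) and for irreducible totally real cubics \cite{Sa}.

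The proof of Theorem \ref{root} follows the outline used in \cite{LMW,Ya,Lin}: a closing lemma, a growth of dimension, and the spectral gap. The last step is in the spirit of Venkatesh \cite{Ve}, and the closing lemma is related to those in \cite{EMV,LMMSW}. The middle step uses no projection theorem. It is an entropy argument with conics of rank one matrices, inspired by the Kakeya-type model of \cite{Ya} and by the counting of configurations in \cite{KT}.

Approximating a translated torus by a unipotent group is the method of \cite{EMS,SZ,Sa}. Sarkar looks for a regular nilpotent direction, which need not exist in higher rank. We use a direction of rank one, which always does. The functions $\Phi_\cC$ imitate Arthur's truncation \cite{Ar}.

The sections are arranged as follows.
\begin{itemize}
\item Section \ref{poly} studies $\Omega_g$ and the expansion of vectors by $g$. Section \ref{nondiv} collects consequences of quantitative nondivergence.
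\item Sections \ref{closing} and \ref{entropy} contain the closing lemma and the entropy argument. They are combined in Section \ref{flows} to prove Theorem \ref{root}.
\item Section \ref{faces} proves Theorem \ref{local} and its analogue near a face. Section \ref{proofs} proves Theorems \ref{rate} and \ref{expansion}, and Section \ref{app} proves Theorem \ref{count}.
\end{itemize}

\section{Convex polytopes}\label{poly}
The aim of this section is Lemma \ref{expand}, which turns lower bounds for the $d_I(g)$ into genericity.

Fix an ordering of $[n]$ and write $g=kua$, with $k\in K$, $a\in A$, and $u$ unipotent and upper triangular for that ordering. If $I$ is an initial segment and $i,j$ are the next two indices, then
\begin{equation}\label{iwa}
d_I(g)=\omega_I(\log a),\qquad \Delta(I;i,j)=\tfrac12\log(1+u_{ij}^2)\ge0.
\end{equation}
For any $I,J\subset[n]$, adding elements to $I\cap J$ one at a time gives a telescoping identity
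\begin{equation}\label{tele}
d_I+d_J-d_{I\cap J}-d_{I\cup J}=\sum_{i\in I\setminus J,\ j\in J\setminus I}\Delta(I_{ij};i,j),
\end{equation}
where $I\cap J\subset I_{ij}\subset(I\cup J)\setminus\{i,j\}$. In particular $d(g)$ is submodular and $r(g)\ge\rho(g)$. Put $\Omega_g(s)=\{\bt:D(g\exp\bt)\ge s\}$.

\begin{lemma}\label{shell}
There is $\bt_*\in\fa$ with $D(g\exp\bt_*)\ge r(g)/n!$. If $r(g)\ge1$ and $s\geq0$, then
\[
\Vol(\Omega_g\setminus\Omega_g(s))\ll\frac{s\Vol(\Omega_g)}{r(g)},\qquad
\Vol(\Omega_g(-s)\setminus\Omega_g)\ll_s\frac{\Vol(\Omega_g)}{r(g)}.
\]
\end{lemma}
\begin{proof}
By submodularity, each of the $n!$ maximal chains determines a point of $\Omega_g$ at which $d_I(g\exp\bt)=0$ for all $I$ in the chain \cite{Ed}. Let $\bt_*$ be their average. At a point whose chain contains $I^c$, we have $d_I(g\exp\bt)=d_I(g)+d_{I^c}(g)$. This gives the first claim. Translate so that $\bt_*=0$. Then $(1-n!s/r(g))\Omega_g\subset\Omega_g(s)$ for $s\le r(g)/n!$, and $\Omega_g(-s)\subset(1+n!s/r(g))\Omega_g$. The volume bounds follow.
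\end{proof}

For a chain $\cC=\{I_1\subset\dots\subset I_{m-1}\}$, put $I_0=\emptyset$, $I_m=[n]$ and $B_l=I_l\setminus I_{l-1}$. Let $G_\cC=\prod_l\SL(\R^{B_l})$, so that $G_\emptyset=G$. We say that $g$ is \emph{$(\cC,L,\epsilon)$-adapted} if
\[
|d_I(g)|\le\epsilon L\quad(I\in\cC),\qquad d_I(g)\ge L\quad(I\in\cI\setminus\cC).
\]

\begin{lemma}\label{expand}
There are $\epsilon,c>0$ with the following property. Let $g$ be $(\cC,L,\epsilon)$-adapted with $L\ge1$, and let $v\in\cV=\bigwedge^k\fg$. Then
\[
\sup_{\bt\in\fa_1}\|g\exp(\bt)v\|\gg e^{cL}\dist(v,\cV^{G_\cC}),
\]
where $\cV^{G_\cC}$ is the space of fixed vectors. If $v$ is integral and not fixed by $P_\cC$, the supremum is $\gg e^{cL}$.
\end{lemma}
\begin{proof}
Distinct characters are linearly independent on $\fa_1$. So the supremum is comparable to $\max_\chi\|gv_\chi\|$, where the $v_\chi$ are the weight components of $v$. These are integral if $v$ is, and $A$ normalizes $G_\cC$ and $P_\cC$. We may therefore assume that $v$ has weight $\chi$, and estimate $\|gv\|$.

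For any ordering and any consecutive indices $i,j$, the components of $uv$ of weights $\chi$ and $\chi+\omega_{\{i\}}-\omega_{\{j\}}$ are $v$ and $u_{ij}E_{ij}v$. Hence
\begin{equation}\label{weight}
\|gv\|^2\ge e^{2\chi(\log a)}\bigl(\|v\|^2+u_{ij}^2\|E_{ij}v\|^2\bigr).
\end{equation}
Write $\chi=\sum_{I\in\cC'}m_I\omega_I$, with $\cC'$ a chain and the $m_I$ positive integers. If the members of $\cC'$ are initial segments, then $\chi(\log a)=\sum m_Id_I(g)$. If $\cC'\not\subset\cC$, we get $\|gv\|\ge e^{L-O(\epsilon L)}\|v\|$ and are done. So let $\cC'\subset\cC$. Then $\chi(\log a)=O(\epsilon L)$ for every ordering in which the members of $\cC$ are initial segments.

Join two indices $i,j\in B_l$ if $\Delta(I;i,j)\ge L/n^2$ for some $I$ with $I_{l-1}\subset I\subset I_l\setminus\{i,j\}$. For $\emptyset\neq J\subsetneq B_l$, apply \eqref{tele} to $I_{l-1}\cup J$ and $I_l\setminus J$. The left side is at least $L$, so some edge joins $J$ to $B_l\setminus J$. Thus each block is connected, and the $E_{ij}$ for joined pairs, taken in both orders, generate the Lie algebra of $G_\cC$. For such pairs \eqref{iwa} and \eqref{weight} give $\|gv\|\gg e^{L/n^2-O(\epsilon L)}\|E_{ij}v\|$. This proves the first claim. It also proves the second unless $G_\cC$ fixes $v$.

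Suppose finally that $v$ is integral and fixed by $G_\cC$ but not by $P_\cC$. Then $E_{ij}v\ne0$ for some $l$ and some $(i,j)\in B_l\times B_{l+1}$. Since $G_\cC$ acts irreducibly on this block of matrices, the same holds for all such $(i,j)$. Write $g=kzup$, where $p\in G_\cC$, $u$ is in the unipotent radical of $P_\cC$, and $z\in A$ commutes with $G_\cC$. Then $\log z=O(\epsilon L)$. If $u'$ is the $(l,l+1)$ block of $u$, comparing weight components gives $\|gv\|\gg e^{-O(\epsilon L)}(1+\|u'\|)$. On the other hand,
\[
e^L\le\|ge_{I_{l-1}\cup B_{l+1}}\|\ll e^{O(\epsilon L)}(1+\|u'\|)^n.
\]
The lemma follows on taking $\epsilon$ small.
\end{proof}

\section{Nondivergence}\label{nondiv}
We use the theorem of Kleinbock and Margulis in the following form. As before, $v_\fm$ is the wedge product of a basis of the integer points of $\fm$.

\begin{theorem}[{\cite[Proposition 3.4 and Theorem 5.2]{KM98}}]\label{KM}
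Let $\mathcal F$ be a finite dimensional space of real analytic functions on $\R^d$, and let $B\subset\R^d$ be a ball. Let $\Theta(t):\R^k\to\R^{k'}$ be injective linear maps with entries in $\mathcal F$. Suppose that $\sup_{t\in B}\|\Theta(t)v_\fm\|\ge\beta^{\dim\fm}$ for all nonzero rational subspaces $\fm\subset\R^k$. Then the proportion of $t\in B$ for which $\Theta(t)\Z^k$ has a nonzero vector shorter than $\epsilon\beta$ is $O(\epsilon^\alpha)$. Here $\alpha>0$ and the implied constant depend only on $\mathcal F,B,k,k'$.
\end{theorem}

To obtain this form, apply the cited theorem to $\beta^{-1}(\Theta^{\mathsf T}\Theta)^{1/2}$ on finitely many small balls. On a finite dimensional space of analytic functions, the supremum norms over any two balls are equivalent.

For $y\in X$, put $\xi(y)=\tilde y^{-1}E\tilde y$. This is the direction of the flow, written in a reduced basis of $y$.

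\begin{definition}
Let $L_0=n^2(n+2)$. A point $y$ is \emph{$S$-good} if $\hgt(y)\le S$ and $|\tr(M\xi(y))|\ge S^{-L_0}$ for every nonzero $M\in\fg_\Z$ with $\|M\|\le S$.
\end{definition}

\begin{lemma}\label{good}
Let $(g_t)$ be an $R$-generic family of the form $(u(t)h)_{t\in[0,T]}$ or $(g\exp(\bt)h)_{\bt\in\fa_1}$. For $1\le S\le R^\kappa$, the proportion of parameters for which $g_t\Gamma$ is not $S$-good is $O(S^{-\kappa})$. In the first case $1+T\gg R^{1/2}$, and the same bound holds for the proportion of integers in $[0,T]$.
\end{lemma}
\begin{proof}
Apply Theorem \ref{KM} to $\Ad(g_t)$, after rescaling $[0,T]$ to $[0,1]$. Outside a proportion $O(S^{-\kappa})$, the lattice $\Ad(g_t)\fg_\Z$ has no nonzero vector shorter than $S^{-c}$. By reduction theory this gives $\hgt(g_t\Gamma)\le S$, if $c$ is small and $S$ is large.

If the height is at most $S$ and the point is not $S$-good, the lattice contains $Y\ne0$ with $\|Y\|\ll S^{n+1}$ and $|\tr(EY)|\le S^{-L_0}$. Consider $\Theta(t)M=(Y,S^{L_0}\tr(EY))$, where $Y=\Ad(g_t)M$. We have $\|\Theta(t)v_\fm\|\geq\|g_tv_\fm\|$ for all $\fm$, and $\|\Theta(t)v_\fg\|\gg S^{L_0}$. So Theorem \ref{KM} applies with $\beta\asymp S^{n+2}$, and bounds the proportion of such $t$ by $O(S^{-\alpha})$.

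In the unipotent case, both conditions on short vectors change only by constant factors when $t$ moves by at most $1$. This gives the statement on integers. Finally, Minkowski's theorem gives $M\neq0$ with $\|\Ad(h)M\|\ll1$, so $R\ll(1+T)^2$.
\end{proof}

\begin{lemma}\label{stab}
Let $\cV$ be an exterior power of $\fg$ or of $\End(\fg)$. Let $S$ be large and let $y$ be $S$-good.
\begin{enumerate}
\item If $v\in\cV$ is integral, not fixed by $G$, and $\|v\|\le S^{1/2}$, then $\|E\tilde yv\|\ge S^{-C}$.
\item If also $\hgt(y)\le S^c$ and $T\ge S^{C}$, then $(u(t)\tilde y)_{0\le t\le T}$ is $S^{1/4}$-generic.
\end{enumerate}
\end{lemma}
\begin{proof}
Some coordinate of the map $Y\mapsto Yv$ is a nonzero linear form on $\fg$. A fixed multiple of it equals $\tr(MY)$ with $M\in\fg_\Z$ and $\|M\|\ll\|v\|$. Thus $\|\xi(y)v\|\gg S^{-L_0}$. Since $E\tilde yv=\tilde y\xi(y)v$, this proves (1).

For (2), note that $v_\fm$ is not fixed by $G$, because $\fg$ is simple. If $\|v_\fm\|>S^{1/2}$, then $\|\tilde yv_\fm\|\ge S^{1/4}$. Otherwise (1) bounds from below the linear coefficient of the polynomial $t\mapsto u(t)\tilde yv_\fm$, whose degree is bounded.
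\end{proof}

\section{A closing lemma}\label{closing}
We now show that along a generic orbit, $\xi(y)$ does not concentrate near any proper real subspace. In this section and the next two we argue along sequences with $\lambda\to\infty$. We write $U\lesssim U'$ for $U\le\lambda^{o(1)}U'$, where the $o(1)$ depends only on the position in the sequence.

\begin{proposition}\label{nonconc}
For each $0\le d<\dim\fg$ there is $\kappa_d>0$ with the following property. Let $(u(t)h)_{0\le t\le T}$ be $R$-generic, let $W\subset\fg$ be a subspace of dimension $d$, and let $1\le\lambda\le R^{\kappa_d}$. Then the proportion of integers $j\in[0,T]$ with $\dist(\xi(u(j)h\Gamma),W)\le\lambda^{-1}$ is at most $\kappa_d^{-1}\lambda^{-\kappa_d}$.
\end{proposition}
\begin{proof}
We use induction on $d$. If the statement fails for $d$, there is a sequence of counterexamples with $\lambda\to\infty$ and $\lambda=R^{o(1)}$, along which the set $\cJ$ of integers in question has proportion $\gtrsim1$. Let $g_j$ be the chosen representative of $u(j)h\Gamma$, and put $\xi_j=g_j^{-1}Eg_j$. By Lemma \ref{good} we may shrink $\cJ$ so that $\|g_j\|\lesssim1$ on $\cJ$. Then $\|\xi_j\|\gtrsim1$, which is absurd if $d=0$. Assume $d\ge1$.

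\emph{An algebra of small height.} For $s>0$, let $\Gamma_s$ be the set of $\gamma\in\Gamma$ with $\|\gamma\|\le\lambda^s$ such that $\Ad\gamma$ maps every unit vector of $W$ to within $\lambda^{-1/2}$ of $W$. Let $\cR_s\subset\End(\fg)$ be the unital real algebra generated by $\Ad\Gamma_s$. It is spanned by words of length at most $(\dim\fg)^2$. These are integral, have norm at most $\lambda^{Cs}$, and map unit vectors of $W$ to within $\lambda^{Cs-1/2}$ of $W$. If they spanned $\End(\fg)$, then by Cramer's rule every operator of norm one would preserve $W$ up to $\lambda^{Cs-1/2}$. So $\cR_s\ne\End(\fg)$ for $s\le s_0$, where $s_0$ is a small constant.

Let $\ell$ be a large constant, chosen below. The algebras $\cR_s$ increase with $s$. After passing to a subsequence, there is therefore a fixed $s=s_0\ell^{-i}$ with $\cR_s=\cR_{s/\ell}$. Call this algebra $\cR$, and let $v$ be the wedge product of a basis of $\cR\cap\End(\fg_\Z)$. Then $\|v\|\le S^{1/2}$ with $S=\lambda^{Cs/\ell}$. Conjugation by $\gamma\in\Gamma_s$ preserves this lattice, so $\gamma v=\pm v$.

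\emph{Returns lie in $\Gamma_s$.} For $j,j'\in\cJ$ with $|j-j'|\le\lambda^{s/2}$, put $\gamma_{jj'}=g_{j'}^{-1}u(j'-j)g_j\in\Gamma$. It has norm at most $\lambda^s$, and $\Ad(\gamma_{jj'})\xi_j=\xi_{j'}$.

Fix $\gamma\in\Gamma\setminus\Gamma_s$ with $\|\gamma\|\le\lambda^s$. For some unit vector $Y\perp W$, the linear form $\langle Y,\Ad(\gamma)\,\cdot\,\rangle$ has norm greater than $\lambda^{-1/2}$ on $W$. If both $\xi_j$ and $\Ad(\gamma)\xi_j$ lie within $\lambda^{-1}$ of $W$, then $\xi_j$ lies within $\lambda^{Cs-1/2}\le\lambda^{-1/4}$ of the kernel of this form in $W$. By induction, such $j$ have proportion $O(\lambda^{-\kappa_{d-1}/4})$. There are $O(\lambda^{n^2s})$ choices of $\gamma$. So if $s_0$ is small, we may remove all these $j$ from $\cJ$ at negligible cost. Afterwards every $\gamma_{jj'}$ lies in $\Gamma_s$. By Lemma \ref{good} we may also assume that $g_j\Gamma$ is $S$-good for all $j\in\cJ$.

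\emph{The contradiction.} Since $T\gg R^{1/2}$, some interval of length $\lambda^{s/2}$ contains $\gtrsim\lambda^{s/2}$ points of $\cJ$. Fix one of them, $j$. For every other one, $j'$, we have $u(j'-j)g_jv=\pm g_{j'}v$, which has norm $\lesssim S$. The polynomial $t\mapsto u(t)g_jv$ has bounded degree. Lagrange interpolation at points separated by $\gtrsim\lambda^{s/2}$ gives
\begin{equation}\label{almost}
\|Eg_jv\|\lesssim S\lambda^{-s/2}.
\end{equation}

The vector $v$ is not fixed by $G$. Otherwise $\{g\in G:\Ad g\in\cR\}$ would be a normal subgroup. It contains elements $\gamma_{jj'}$ of large norm, so it would be all of $G$. As $\fg$ is absolutely irreducible, Burnside's theorem would give $\cR=\End(\fg)$. Lemma \ref{stab}(1) now shows that $\|Eg_jv\|\geq S^{-C}$. This contradicts \eqref{almost} when $\ell$ is large.
\end{proof}

\section{Auxiliary results on entropy}\label{entropy}
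This section contains the geometric part of the argument and involves no lattice.

For a random vector $Z$, let $[Z]$ be the cube of the grid of mesh $\lambda^{-1}$ that contains it. Let $H(Z)$ be the Shannon entropy of $[Z]$ divided by $\log\lambda$, and define joint and conditional entropies in the same way. \emph{With high probability} means with probability $1-o(1)$. We use the chain rule and three standard facts. In the first two, $\|Z\|\le\lambda^{O(1)}$.
\begin{itemize}
\item If, on an event of high probability, each value of $[Z']$ leaves $\lesssim\lambda^b$ possibilities for $[Z]$, then $H(Z\mid Z')\le b+o(1)$.
\item If with high probability the observed value of $[Z]$ has conditional probability $\lesssim\lambda^{-b}$ given some data, then its conditional entropy given those data is at least $b-o(1)$.
\item For probability measures $\mu,\mu'$ and an event $\mathcal E$, the Kullback--Leibler divergence of $\mu$ from $\mu'$ is at least $\mu(\mathcal E)\log(1/\mu'(\mathcal E))-\log2$.
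\end{itemize}

Let $\mathcal N$ be the set of matrices in $\fg$ of rank one and norm one. For $F\in\mathcal N$ we have $F^2=0$ and $\dim[\fg,F]=2n-2$. The \emph{normalization} of a nonzero matrix $Y$ is $Y/\|Y\|$.

\begin{proposition}\label{growth}
Let $(F,F',F'',t)$ be random elements of $\mathcal N^3\times\R$, depending on $\lambda$, with $|t|\lesssim1$. Assume the following.
\begin{enumerate}
\item $F$, $F'$ and $F''$ have the same law.
\item With high probability, $F$ is the normalization of $\Ad(e+tF')F''$.
\item $H(F',F'',t)\ge2H(F)+1-o(1)$.
\item For every $\epsilon>0$ there is $b>0$ such that, for large $\lambda$, every linear form $l$ of norm one on $\fg$ satisfies $\mathbb P(|l(F)|\le\lambda^{-\epsilon})\le\lambda^{-b}$.
\end{enumerate}
Then $H(F)\ge2n-3-o(1)$.
\end{proposition}
\begin{proof}
Put $k=2n-3$, and let $Y_0$ have the law of $F$. For $i=1,\dots,k$ in turn, draw $(F_i,Y_i,t_i)$ from the law of $(F',F'',t)$ conditioned on $[F]=[Y_{i-1}]$, independently of the rest of the past. By (1), every $F_i$ and $Y_i$ has the law of $F$. By (3), each step adds at least $H(F)+1-o(1)$ to the joint entropy.

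By (2), with high probability each $Y_{i-1}$ lies within $\lesssim\lambda^{-1}$ of the normalization of $\Ad\bigl((e+t_iF_i)\cdots(e+t_kF_k)\bigr)Y_k$. So $Y_0,\dots,Y_{k-1}$ have conditional entropy $o(1)$ given $\mathbf F=(F_1,\dots,F_k,Y_k)$ and $\tau=(t_1,\dots,t_k)$. It follows that
\begin{equation}\label{indep}
H(\mathbf F,\tau)\ge(k+1)H(F)+k-o(1).
\end{equation}

Choose $1\le Q\lesssim1$ with $|t|\le Q$. Let $\mu'$ be the law under which the entries of $\mathbf F$ are independent copies of $F$, and $\tau$ is independent of them and uniform on a union of $\lesssim\lambda^k$ grid cubes covering $[-Q,Q]^k$. By \eqref{indep}, the divergence of the discretized law of $(\mathbf F,\tau)$ from that of $\mu'$ is $o(\log\lambda)$. Hence a union of cubes of $\mu'$-measure at most $\lambda^{-b}$, with $b>0$ fixed, has actual probability $o(1)$.

Consider the polynomials
\[
Y(\tau)=\Ad\bigl((e+t_1F_1)\cdots(e+t_kF_k)\bigr)Y_k,\qquad
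\Jac(\tau)=Y\wedge\partial_1Y\wedge\dots\wedge\partial_kY.
\]
We have $\Jac(0)=Y_k\wedge[F_1,Y_k]\wedge\dots\wedge[F_k,Y_k]$. If $W\subset\fg$ has dimension at most $k$, some unit vector of $[\fg,Y_k]$ is orthogonal to $W$. So there is a linear form $l$ of norm one with $\dist([Z,Y_k],W)\gg|l(Z)|$ for all $Z\in\fg$. The constant is uniform because $\mathcal N$ is a single orbit of the orthogonal group.

Fix a small $\epsilon>0$. Applying (4) successively to $F_1,\dots,F_k$, we find that $\|\Jac(0)\|\ge\lambda^{-\epsilon/2}$ outside a set of $\mu'$-measure $\lambda^{-b}$, for some $b>0$. The sublevel estimate for polynomials of bounded degree then gives $\|\Jac(\tau)\|\ge2\lambda^{-\epsilon}$ outside a set of $\mu'$-measure $\lambda^{-b'}$, with $b'>0$. As $\Jac$ varies by $\lesssim\lambda^{-1}$ on each cube, we conclude that $\|\Jac(\tau)\|\ge\lambda^{-\epsilon}$ with high probability under the actual law.

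On that event, the differential of $Y/\|Y\|$ at $\tau$ has least singular value $\gtrsim\lambda^{-\epsilon}$, and the second derivatives are $\lesssim1$. So within a box of diameter $\lambda^{-2\epsilon}$, the cubes $[\mathbf F]$ and $[Y_0]$ determine $\tau$ up to $\lesssim\lambda^{-1+2\epsilon}$. In all they leave $\lesssim\lambda^{4k\epsilon}$ possibilities for $[\tau]$. Using \eqref{indep} again,
\[
k-o(1)\le H(\tau\mid\mathbf F)\le H(Y_0)+4k\epsilon+o(1).
\]
Since $\epsilon$ is arbitrary, the proposition follows.
\end{proof}

\section{Equidistribution of root flows}\label{flows}
Here we prove Theorem \ref{root}. Put $a(\lambda)=\diag(\lambda,1,\dots,1,\lambda^{-1})$, so that $a(\lambda)u(t)a(\lambda)^{-1}=u(\lambda^2t)$. We use the decay of matrix coefficients \cite{KM96}: if $\int f\,dm_X=0$, then
\begin{equation}\label{mix}
\Bigl|\int f(gx)f(x)\,dm_X(x)\Bigr|\ll\|g\|^{-c}\lip f^2.
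\end{equation}

Suppose that the theorem is false. Then there is a sequence of $R$-generic orbits with $R\to\infty$, and of real functions with $\lip f\le1$ and $\int f\,dm_X=0$, such that
\[
\frac1T\int_0^Tf(u(t)x)\,dt\ge4\eta,\qquad x=h\Gamma,\qquad\eta=R^{-o(1)}.
\]
Decreasing $\eta$, we may assume that $\eta\to0$.

\subsection{Choice of a random point and a scale}
Put $\lambda_i=R^{2^{-i}}$ for $\nu\le i\le2\nu$, where $\nu\to\infty$ so slowly that $\nu/\eta=\lambda_{2\nu}^{o(1)}$.

The function $B(\tau)=\int_0^\tau(f(u(t)x)-\eta)\,dt$ is $2$-Lipschitz, and $B(T)\ge3\eta T$. The last times at which $B$ takes the values in $[0,B(T)]$ therefore form a set of measure at least $3\eta T/2$. At such a time $\tau$, the point $y=u(\tau)x$ satisfies
\begin{equation}\label{bias}
\frac1\ell\int_0^\ell f(u(t)y)\,dt\ge\eta\qquad(0<\ell\le T-\tau).
\end{equation}
Discard the times $\tau>T-\lambda_\nu$, and those for which $y$ or some $a(\lambda_i)^{-1}y$ has height greater than $(\nu/\eta)^C$. Each family $(a(\lambda_i)^{-1}u(t)h)$ is an $R^{1-o(1)}$-generic piece of a $u$-orbit. So by Lemma \ref{good} a set of measure at least $\eta T$ remains. Let $\tau$ be uniformly distributed on it, and let $y=u(\tau)x$.

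Define random elements of $\Gamma$ by
\[
\gamma(\lambda_i)=\tilde y^{-1}\,a(\lambda_i)\,\widetilde{a(\lambda_i)^{-1}y}.
\]
Since $\|\gamma(\lambda_i)\|\le\lambda_i^2$, the Shannon entropy of $\gamma(\lambda_i)$ divided by $\log\lambda_i$ is bounded. For some $i>\nu$, this ratio therefore exceeds the one for $i-1$ by at most $O(1/\nu)$. Put $\lambda=\lambda_i$ and $a=a(\lambda)$. As $\lambda_{i-1}=\lambda^2$, in the notation of Section \ref{entropy} we have
\begin{equation}\label{station}
H(\gamma(\lambda^2))\ge2H(\gamma(\lambda))-o(1).
\end{equation}
Moreover $\lambda=R^{o(1)}$ and $\eta\gtrsim1$, and the points $y$, $a^{-1}y$, $a^{-2}y$ have height $\lesssim1$.

Write $\tau/\lambda^2=j+\theta$ with $j\in\Z$ and $0\le\theta<1$. Let $g_j$ be the chosen representative of $u(j)a^{-1}x$. Then $w=u(\theta)g_j$ represents $a^{-1}y$, and $\|w\|\lesssim1$. The law of $(j,\theta)$ has density $O(1/\eta)$ with respect to the uniform law. With probability $1-O(\eta)$, the conditional density of $\theta$ given $j$ is at most $\eta^{-2}$. Put
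\[
\gamma_+=\tilde y^{-1}aw,\qquad\gamma_-=(\widetilde{a^{-2}y})^{-1}a^{-1}w.
\]
Both lie in $\Gamma$, and $\gamma(\lambda^2)=\gamma_+\gamma_-^{-1}$. Also $\gamma_+^{-1}\gamma(\lambda)$ has norm $\lesssim1$, so $H(\gamma_+)=H(\gamma(\lambda))+o(1)$.

\subsection{A conic of rank one matrices}
Write $e_i^*$ for the standard row vectors, and define
\[
\zeta_\theta=w^{-1}E_{n1}w=g_j^{-1}(e_n-\theta e_1)(e_1^*+\theta e_n^*)g_j,\qquad z=g_j^{-1}(E_{11}+E_{nn})g_j.
\]
Let $\theta',\theta''$ be further copies of $\theta$, the three being independent given $j$. With high probability they are $\eta^3$-separated. Let $F,F',F''$ be the normalizations of $\zeta_\theta,\zeta_{\theta'},\zeta_{\theta''}$.

\begin{lemma}\label{compare}
Up to errors $o(1)$, we have
\[
H(\gamma(\lambda))\ge H(F)+1,\qquad H(\gamma(\lambda^2))\le H(z)+4,\qquad H(F',F'')\ge H(z)+2.
\]
\end{lemma}
\begin{proof}
In this proof, the constants in $O(\cdot)$ are allowed to be $\lambda^{o(1)}$. Put $p=w^{-1}e_n$ and $q=e_1^*w$, so that $\zeta_\theta=pq$. We have
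\[
\gamma_+=\lambda(\tilde y^{-1}e_1)q+O(1),\qquad\gamma_+^{-1}=\lambda p(e_n^*\tilde y)+O(1).
\]
Hence $\gamma_+$ determines $\pm F$ up to $O(\lambda^{-1})$. If two samples have the same $j$ and $\gamma_+$, then $u(\lambda^2(\theta_1-\theta_2))=\tilde y_1\tilde y_2^{-1}$, so $\theta_1-\theta_2=O(\lambda^{-2})$. Thus $H(\gamma_+\mid j)\ge2-o(1)$, while $H(F\mid j)\le1+o(1)$. The first inequality follows from
\[
H(\gamma_+)\ge H(F)+H(\gamma_+\mid F)-o(1)\ge H(F)+H(\gamma_+\mid j)-H(F\mid j)-o(1).
\]

For the second, it suffices to show that $H(\gamma_\pm\mid z)\le2+o(1)$. Fix the cube $[z]$ and a value $z_0$ of $z$ in it. Since $zp=p$ and $qz=q$, both $(e-z_0)p$ and $q(e-z_0)$ are $O(\lambda^{-1})$. Divide the samples into $O(\lambda^2)$ classes according to the direction of $z_0p$ in the plane $z_0\R^n$, to precision $\lambda^{-2}$. Take two samples in one class, and put $b=w_1w_2^{-1}$. For some scalar $\sigma=O(1)$,
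\[
b_{1n}=q_1p_2=q_1z_0p_2+O(\lambda^{-2})=\sigma q_1z_0p_1+O(\lambda^{-2})=\sigma q_1p_1+O(\lambda^{-2})=O(\lambda^{-2}).
\]
Also $b$ commutes with $E_{11}+E_{nn}$ up to $O(\lambda^{-1})$, so $b_{1k},b_{kn}=O(\lambda^{-1})$ for $1<k<n$. Therefore $aba^{-1}=O(1)$. The quotient of the two values of $\gamma_+$ is $\tilde y_1^{-1}aba^{-1}\tilde y_2$, an integral matrix of norm $O(1)$. So each class gives $\lambda^{o(1)}$ values of $\gamma_+$. The argument for $\gamma_-$ is the same, with the indices $1$ and $n$ exchanged.

For the third, a computation in $\mathfrak{sl}(2)$ gives
\[
z=\frac{F'F''+F''F'}{\tr(F'F'')},\qquad\tr(\zeta_{\theta'}\zeta_{\theta''})=-(\theta'-\theta'')^2.
\]
Hence $H(z\mid F',F'')=o(1)$. Given $j$, the cubes $[F']$ and $[F'']$ determine $\theta'$ and $\theta''$ up to $O(\lambda^{-1})$. As $z$ is a function of $j$, we get $H(F',F''\mid z)\ge H(F',F''\mid j)\ge2-o(1)$.
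\end{proof}

\begin{lemma}\label{full}
$H(\gamma(\lambda))\ge2n-2-o(1)$.
\end{lemma}
\begin{proof}
We check the hypotheses of Proposition \ref{growth}. The first is clear. If $\theta,\theta',\theta''$ are $\eta^3$-separated, put
\[
t=\|\zeta_{\theta'}\|\Bigl(\frac1{\theta'-\theta}-\frac1{\theta'-\theta''}\Bigr),
\]
and otherwise put $t=0$. In the separated case, multiplying out gives
\[
\Ad(e+tF')\zeta_{\theta''}=\Bigl(\frac{\theta'-\theta''}{\theta'-\theta}\Bigr)^2\zeta_\theta.
\]
This is (2).

By \eqref{station} and Lemma \ref{compare}, up to errors $o(1)$,
\[
H(F',F'')\ge H(\gamma(\lambda^2))-2\ge2H(\gamma(\lambda))-2\ge2H(F).
\]
Given the exact values of $j,\theta',\theta''$, the formula for $t$ is injective in $\theta$, with derivative $\gtrsim1$. Hence $H(t\mid F',F'')\ge1-o(1)$, and (3) follows.

For a linear form $l$ of norm one, $l(\zeta_\theta)$ is a quadratic polynomial in $\theta$ with leading coefficient $-l(\xi(u(j)a^{-1}x))$. By Proposition \ref{nonconc} applied to $\ker l$, this coefficient has size at least $\lambda^{-\epsilon/2}$, except for a proportion $O(\lambda^{-c\epsilon})$ of the integers $j$. For the remaining $j$, the set of $\theta$ with $|l(\zeta_\theta)|\lesssim\lambda^{-\epsilon}$ has measure $\lesssim\lambda^{-\epsilon/4}$. Since $(j,\theta)$ has density $\lesssim1$, we obtain (4).

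Thus $H(F)\ge2n-3-o(1)$, and the first inequality of Lemma \ref{compare} finishes the proof.
\end{proof}

\subsection{The spectral gap}
Let $\ell=\lambda^{1/2}$, and let $Z\subset X$ be the set of points $x'$ with $\ell^{-1}\int_0^\ell f(u(t)x')\,dt\ge\eta/2$. By \eqref{mix} and Chebyshev's inequality, $m_X(Z)\lesssim\lambda^{-c}$.

Choose $\epsilon=\lambda^{-o(1)}$ smaller than $\eta^2$ and than the injectivity radius at every sample $y$. Put
\[
\mathcal B=\{b\in G:\|b-e\|\le\epsilon,\ \|a^{-1}ba-e\|\le\epsilon\}.
\]
This set has Haar measure $\gtrsim\lambda^{-(2n-2)}$. For $b\in\mathcal B$ we have $b^{-1}Eb=\sigma E+O(\epsilon/\lambda)$, with $\sigma=1+O(\epsilon)$. Hence $u(t)b=(e+O(\epsilon))u(\sigma t)$ for $0\le t\le\ell$. By \eqref{bias}, $\mathcal By\subset Z$ for every sample $y$.

Choose one sample for each value of $\gamma(\lambda)$. If $\mathcal By_1$ meets $\mathcal By_2$, then $y_2=by_1$, where $b$ and $a^{-1}ba$ are bounded. Comparing representatives, we see that the two values of $\gamma(\lambda)$ differ by left and right multiplication by elements of $\Gamma$ of norm $\lesssim1$. So the sets $\mathcal By$ overlap with multiplicity $\lesssim1$. Consequently $\gamma(\lambda)$ takes $\lesssim\lambda^{2n-2-c}$ values. This contradicts Lemma \ref{full} and proves Theorem \ref{root}.\qed

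\section{Equidistribution inside the polytope and near its faces}\label{faces}
We return to diagonal orbits. Throughout this section $\lip f\le1$ and $\lip\phi\le1$, and $\phi$ is supported in $\fa_1$.

\begin{proof}[Proof of Theorem \ref{local}]
We may assume that $L=D(g)$ is large. The vector $v_\fm$ is integral and lies outside the rational subspace of $G$-fixed vectors. So $\tilde xv_\fm$ is at distance $\gg\hgt(x)^{-C}$ from that subspace. By Lemma \ref{expand} with $\cC=\emptyset$, the family $(g\exp(\bt)\tilde x)_{\bt\in\fa_1}$ is $R$-generic with $R\gg e^{cL}\hgt(x)^{-C}$. The theorem is trivial when $\hgt(x)$ exceeds a small power of $e^L$, so we may take $R=e^{cL/2}$.

The rank one idempotent $p=gE_{11}g^{-1}$ has norm $\|ge_1\|\|ge_{[n]\setminus\{1\}}\|\ge e^{2L}$ and trace $1$. Hence $p/\|p\|=\pm kEk^{-1}+O(1/\|p\|)$ for some $k\in K$. Let $T=e^{L/2}$ and $0\le\tau\le T$, and put $s=\pm\tau/\|p\|$. Then
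\[
g\exp\bigl(s(E_{11}-\tfrac1ne)\bigr)g^{-1}=e^{-s/n}\bigl(e+(e^s-1)p\bigr)=\bigl(e+O(T^3/\|p\|)\bigr)ku(\tau)k^{-1}.
\]
Shifting $\bt$ by $s(E_{11}-\frac1ne)$ changes $\phi$ by $O(T/\|p\|)$. Averaging over $\tau$ and writing $y_\bt=k^{-1}g\exp(\bt)x$, we get
\[
\int\phi(\bt)f(g\exp(\bt)x)\,d\bt=\int\phi(\bt)\,\frac1T\int_0^Tf(ku(\tau)y_\bt)\,d\tau\,d\bt+O(e^{-L/2}).
\]
Let $S$ be a small power of $e^L$. By Lemma \ref{good}, outside a set of $\bt$ of measure $O(S^{-\kappa})$, the point $y_\bt$ is $S$-good and has height at most $S^c$. By Lemma \ref{stab}(2) and Theorem \ref{root}, the inner average is then $\int f\,dm_X+O(S^{-\kappa})$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{compact}]
Replace $g$ by $g\exp\bt_*$, with $\bt_*$ as in Lemma \ref{shell}, and integrate Theorem \ref{local} over the points of $Ax$.
\end{proof}

For a chain $\cC$, put
\[
\mathrm{Err}_\cC(g)=\int\phi(\bt)\bigl(f(g\exp(\bt)x_e)-f_\cC(g\exp\bt)\bigr)\,d\bt.
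\]

\begin{proposition}\label{face}
There is $\epsilon>0$ such that $\mathrm{Err}_\cC(g)\ll e^{-\kappa L}$ whenever $g$ is $(\cC,L,\epsilon)$-adapted with $L\geq1$.
\end{proposition}
\begin{proof}
We use induction on $n$, the case $n=1$ being trivial. The empty chain is covered by Theorem \ref{local}. Otherwise let $I$ be the smallest member of $\cC$. Conjugating by a signed permutation matrix, we may assume that $I$ is an initial segment of $[n]$. Let $\fu$ and $\fu^-$ be the upper right and lower left blocks for the partition $(I,I^c)$, and let $\fp$ be the Lie algebra of $P_{\{I\}}$.

Write $g=kz(e+B)\diag(g_1,g_2)$, where $k\in K$, $B\in\fu$, $\det g_1=\det g_2=1$, and $z\in A$ is scalar on the two blocks. Then $\log z=O(\epsilon L)$. Absorb $kz$ into $f$. This costs a factor $e^{O(\epsilon L)}$ and leaves $g$ adapted with parameters $L/2$ and $O(\epsilon)$. The factor is harmless, because the exponents below do not depend on $\epsilon$ once $\epsilon$ is small.

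Write $\exp\bt=z_\sigma\diag(\exp\bt',\exp\bt'')$, where $\bt',\bt''$ have trace zero, and $z_\sigma$ is scalar on the blocks and acts on $\fu$ by $e^\sigma$. With $h=\diag(g_1\exp\bt',g_2\exp\bt'')$, we have
\[
f(g\exp(\bt)x_e)=F_\sigma(e^{-\sigma}B),\qquad\text{where }F_\sigma(Y)=f(z_\sigma(e+Y)hx_e).
\]
For bounded $\sigma$, the function $F_\sigma(Y)$ is $O(1)$-Lipschitz in $(\sigma,Y)$. It is periodic in $Y\in\fu$, with characters $\exp(2\pi i\tr(\xi Y)/q)$. Here $q$ is the level of $\Gamma$, and $\xi$ runs over $\Ad(h)\fu^-_\Z$.

For $\xi_0\in\fu^-$, put $\xi=\Ad(h)\xi_0$ and $\Theta(\bt',\bt'')\xi_0=(\xi,\tr(\xi B))$. Up to a fixed isomorphism, $\Theta$ is $\Ad((e+B)h)$ followed by the projection to $\fg/\fp$. So for a nonzero rational subspace $\fm\subset\fu^-$,
\[
\|\Theta v_\fm\|\asymp\|g\exp(\bt)(v_\fm\wedge v_\fp)\|\qquad(\bt\in\fa_1).
\]
The integral vector $v_\fm\wedge v_\fp$ is not fixed by $P_\cC$, because $[\fu,\fm]\not\subset\fm+\fp$. Apply Lemma \ref{expand} and then Theorem \ref{KM}. Outside a set of $(\bt',\bt'')$ of measure $O(e^{-\kappa L})$, every nonzero vector of $\Theta\fu^-_\Z$ has length at least $3S$, where $S=e^{cL}$. For such $(\bt',\bt'')$, the numbers $\tr(\xi B)$ with $\|\xi\|\le S$ are $S$-separated.

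Convolve $F_\sigma$ with a Schwartz kernel of integral one and width $1/S$ whose Fourier transform is supported in $\{\|\xi\|\le S\}$. This changes $F_\sigma$ by $O(1/S)$. Let $c_\xi(\sigma)$ be the resulting Fourier coefficients. Integration by parts in $\sigma$ bounds the contribution of the nonzero frequencies by a constant times
\[
\sum_{0<\|\xi\|\le S}\frac1{|\tr(\xi B)|}\int_{|\sigma|\ll1}\bigl(|c_\xi(\sigma)|+|c_\xi'(\sigma)|\bigr)\,d\sigma\ll\frac1S.
\]
The last step uses the Cauchy--Schwarz inequality, Parseval's identity and the separation.

We may therefore replace $f(g\exp(\bt)x_e)$ by the mean of $F_\sigma$. For fixed $\sigma$, this mean is an $O(1)$-Lipschitz function of the two blocks of $h$, each taken modulo the principal congruence subgroup of level $q$. We have $d_J(g_1)=d_J(g)$ for $J\subset I$, and $d_J(g_2)=d_{I\cup J}(g)$ for $J\subset I^c$. Apply the induction hypothesis to the integral over $\bt'$ with the empty chain, and then to the integral over $\bt''$ with the chain $\{J\setminus I:J\in\cC,\ J\ne I\}$. The three averages combine to give $f_\cC(g\exp\bt)$.
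\end{proof}

For compactly supported $f$, the condition on the members of $\cC$ can be dropped. If $f$ is supported in $\cK$, Minkowski's theorem gives $C_\cK$ with two properties. First, $f(yx_e)=0$ when some $d_I(y)<-C_\cK$. Second, $f_\cC(y)=0$ when this happens for some $I\in\cC$.

\begin{proposition}\label{chain}
Let $f$ be supported in $\cK$, and let $\cC$ be a chain.
\begin{enumerate}
\item If $d_I(g)\ge L\ge0$ for all $I\in\cI\setminus\cC$, then $\mathrm{Err}_\cC(g)\ll_\cK e^{-\kappa L}$.
\item If $I\in\cC$ and $d_I(g)\geq0$, then $f_\cC(g)-f_{\cC\setminus\{I\}}(g)\ll_\cK e^{-\kappa d_I(g)}$.
\end{enumerate}
\end{proposition}
\begin{proof}
First observe that there are $p\in P_\cC$ for which all $d_J(gp)$ with $J\in\cI\setminus\cC$ are as large as we wish. Indeed, $P_\cC$ is a product of finitely many one-parameter unipotent groups. Each $gpe_J$ is a nonconstant polynomial in the parameters, and all of them tend to infinity along a generic line. Replacing $g$ by $gp$ changes neither $d_I(g)$ for $I\in\cC$, nor $f_{\cC'}(g\exp\bt)$ for $\cC'\subset\cC$.

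For (1), we may assume that $L$ is large and that $d_I(g)\ge-C_\cK-O(1)$ on $\cC$, since otherwise both terms vanish. As $|\cC|<n$, there is $L'=\epsilon^iL$ with $0\le i<n$ such that no $d_I(g)$ lies in $(\epsilon L',L')$. Let $\cC'=\{I\in\cC:d_I(g)\le\epsilon L'\}$. Proposition \ref{face} bounds $\mathrm{Err}_{\cC'}(g)$ and $\mathrm{Err}_{\cC'}(gp)$ by $O(e^{-\kappa L'})$. It also shows that $\mathrm{Err}_\cC(gp)$ can be made arbitrarily small. Now use
\[
\mathrm{Err}_\cC(g)=\mathrm{Err}_{\cC'}(g)-\mathrm{Err}_{\cC'}(gp)+\mathrm{Err}_\cC(gp).
\]

For (2), apply (1) to $gp$ with the chains $\cC$ and $\cC\setminus\{I\}$. This bounds the integral of $\phi(\bt)(f_\cC-f_{\cC\setminus\{I\}})(g\exp\bt)$ by $O_\cK(e^{-\kappa d_I(g)})$. Writing $g\in kAP_\cC$ with $k\in K$, we see that both functions of $\bt$ are $O(1)$-Lipschitz. Taking $\phi$ concentrated on a ball of radius $e^{-cd_I(g)}$ gives the pointwise bound.
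\end{proof}

\section{Proofs of Theorem \ref{rate} and Theorem \ref{expansion}}\label{proofs}
Let $\lip f\le1$, and fix a Lipschitz function $\phi\geq0$ of integral one supported in $\fa_1$. The integral of a function over $\fa$ equals the integral over $\bt_0$ of its $\phi$-averages around $\bt_0$. Implied constants in this section may depend on $\cK$.

\begin{proof}[Proof of the estimate in Theorem \ref{rate}]
For $\bt_0\in\Omega_g$, Theorem \ref{local} shows that the average of $f(g\exp(\bt)x_e)$ around $\bt_0$ is $\int f\,dm_X+O(e^{-\kappa D(g\exp\bt_0)})$. The average is bounded everywhere, and it vanishes outside $\Omega_g(-C')$, where $C'=C_\cK+O(1)$. Integrate over $\bt_0$ and use Lemma \ref{shell}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{expansion}]
The function $\Phi_\cC$ vanishes if $d_I<-C_\cK$ for some $I\in\cC$. If $d_I\ge0$ for some $I\in\cC$, pair the terms of $\Phi_\cC$ that differ only in $I$. Proposition \ref{chain}(2) then gives $\Phi_\cC\ll e^{-\kappa d_I}$. Hence
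\begin{equation}\label{decay}
\Phi_\cC(g;s)\ll e^{-\kappa\|s\|}.
\end{equation}
Since $\Phi_\cC$ is a function on $G/P_\cC$, it depends only on the vectors $ye_I$ with $I\in\cC$. If $f$ is $K$-invariant, it depends only on their lengths. This proves the assertions about the coefficients.

Both sides of the formula are $O((\log\|g\|)^{n-1})$, so we may assume that $\rho=\rho(g)$ is large. Binomial inversion gives $f_\cC=\sum_{\cC'\subset\cC}\Phi_{\cC'}\prod_{I\in\cC\setminus\cC'}\chi_I$. Put
\[
\Psi=\sum_\cC\Phi_\cC\prod_{I\in\cI\setminus\cC}\chi_I.
\]
The averages of $f(g\exp(\bt)x_e)$ and of $\Psi(g\exp\bt)$ around $\bt_0$ both vanish unless $\bt_0\in\Omega_g(-C')$. For such $\bt_0$, let $\cC_0=\{I\in\cI:d_I(g\exp\bt_0)<\rho/3\}$. By \eqref{tele}, incomparable sets $I,J$ satisfy $d_I+d_J\ge\rho-2C'$ at $g\exp\bt_0$. So $\cC_0$ is a chain.

On $\bt_0+\fa_1$ we have $\chi_I=1$ for $I\notin\cC_0$, and $\Phi_\cC\ll e^{-\kappa\rho}$ for $\cC\not\subset\cC_0$. Thus $\Psi=f_{\cC_0}+O(e^{-\kappa\rho})$ there. By Proposition \ref{chain}(1), the two averages differ by $O(e^{-\kappa\rho})$. Integrating over $\bt_0$, we obtain
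\[
\int_\fa f(g\exp(\bt)x_e)\,d\bt=\int_\fa\Psi(g\exp\bt)\,d\bt+O\bigl((\log\|g\|)^{n-1}e^{-\kappa\rho}\bigr).
\]

The term $\cC$ of the last integral equals $\int\Phi_\cC(g;s)v_\cC(s)\,ds$, where $v_\cC(s)$ is the volume of
\[
\{\bt:\ d_I(g\exp\bt)=s_I\ (I\in\cC),\quad d_J(g\exp\bt)\ge0\ (J\notin\cC)\}.
\]
If $\|s\|<\rho/4$, then $d(g)-s$ still has all $\Delta>0$, and $v_\cC(s)=V_\cC(d(g)-s)$. For larger $s$, both quantities are $O((\log\|g\|+\|s\|)^{n-1})$. By \eqref{decay}, this range is absorbed in the error.
\end{proof}

\begin{proof}[Proof of the sharpness in Theorem \ref{rate}]
For $K$-invariant $f$, the part of degree $n-2$ in Theorem \ref{expansion} is $\sum_I\Lambda_I(f)V_{\{I\}}(d(g))$, where
\[
\Lambda_I(f)=\int_{-\infty}^\infty\Phi_{\{I\}}(g;s)\,ds.
\]
Let $f\geq0$ increase to $1$ with bounded Lipschitz norm. The integral over $s<0$ tends to infinity by monotone convergence. The integral over $s\ge0$ stays bounded: for $\cC=\{I\}$, the proof of Proposition \ref{chain}(2) needs only Theorem \ref{local} and Proposition \ref{face}, whose constants do not depend on $\cK$. So all $\Lambda_I(f)$ are positive for a suitable $f$. For the translates in example (2) of Section \ref{results}, the error in Theorem \ref{rate} then has exact order $1/\log T\asymp1/r(g)$.
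\end{proof}

\section{Counting matrices with given eigenvalues}\label{app}
We prove Theorem \ref{count}, using the unfolding of \cite{DRS} and the coordinates of \cite[Section 11]{SZ}. Constants may now depend on the $\alpha_i$. Put $M_\alpha=\diag(\alpha_1,\dots,\alpha_n)$ and $m=n(n-1)/2$.

By \cite{BHC}, $V(\Z)$ is a finite union of $\SL(n,\Z)$-orbits. Each has finite stabilizer and is conjugate to $M_\alpha$ under $\SL(n,\Q)$. Passing to cosets of a principal congruence subgroup, it suffices to treat
\[
\mathsf N(T)=\#\{\gamma\in\Gamma:\|\Ad(g_0\gamma)M_\alpha\|\le T\}
\]
for a fixed $g_0\in G$.

Let $\psi_\epsilon\ge0$ have integral one and support in the $\epsilon$-ball about $g_0\Gamma$, with $\lip{\psi_\epsilon}\ll\epsilon^{-n^2}$. Let $f_\epsilon$ be its average over $K$. Let $\mathsf N_\epsilon(T)$ be the average of the above count over $g_0\Gamma$ with weight $\psi_\epsilon$. Then
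\begin{equation}\label{sandwich}
\mathsf N_\epsilon(e^{-C\epsilon}T)\le\mathsf N(T)\le\mathsf N_\epsilon(e^{C\epsilon}T).
\end{equation}
Unfold using $G=KNA$, where $N$ is the upper unipotent group. For a constant $c_1>0$,
\[
\mathsf N_\epsilon(T)=c_1\int_{\{u\in N:\,\|\Ad(u)M_\alpha\|\le T\}}\int_\fa f_\epsilon(u\exp(\bt)x_e)\,d\bt\,du.
\]

Write $\Ad(u)M_\alpha=M_\alpha+Tx$, with $x$ strictly upper triangular. The domain becomes $\|x\|^2\le1-\|M_\alpha\|^2/T^2$. By \cite[Lemma 11.2 and Proposition 11.5]{SZ}, $du$ is a constant multiple of $T^mdx$, and for $\|x\|\le1$,
\[
ue_I=T^{k_I}\mu_I(x)\,e_{\{1,\dots,|I|\}}+O(T^{k_I-1}),\qquad k_I=\sum_{i\in I}i-\binom{|I|+1}2.
\]
Here $\mu_I$ is a nonzero constant times a monomial in the entries $x_{i,i+1}$. The vector $(k_I)$ has all $\Delta(I;i,j)=1$. So if all $|x_{i,i+1}|\ge T^{-c}$, with $c$ small, and $T$ is large, then
\[
d_I(u)=k_I\log T+\log|\mu_I(x)|+O(T^{-1/2}),\qquad\rho(u)\ge\tfrac12\log T.
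\]
The remaining $x$ have measure $O(T^{-c})$, and for them the inner integral is $O(\epsilon^{-n^2}(\log T)^{n-1})$.

Apply Theorem \ref{expansion} to the $K$-invariant function $f_\epsilon$. All powers of $\log|\mu_I|$ are integrable on the unit ball, so
\begin{equation}\label{smooth}
T^{-m}\mathsf N_\epsilon(T)=P_\epsilon(\log T)+O(\epsilon^{-n^2}T^{-\kappa}).
\end{equation}
The polynomial $P_\epsilon$ has degree $n-1$. Its leading coefficient is a positive multiple of $V_\emptyset((k_I))$ and does not depend on $\epsilon$.

It remains to remove the smoothing. With $\epsilon$ fixed, \eqref{sandwich} and \eqref{smooth} give $\mathsf N(T)\ll T^m(\log T)^{n-1}$. Now put $\beta=\kappa/(4n^2)$, and let $P_j$ denote $P_\epsilon$ for $\epsilon=e^{-\beta j}$. The same two formulas show that $P_j$ is $O(j^{n-1})$ on $[j-1,j+3]$, and hence so is its derivative. They therefore give
\[
e^{-m\ell}\mathsf N(e^\ell)=P_j(\ell)+O(j^{n-1}e^{-\beta j})\qquad(j\le\ell\le j+2).
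\]
Thus $P_{j+1}-P_j=O(j^{n-1}e^{-\beta j})$ on $[j+1,j+2]$, and its coefficients are $O(j^{2n}e^{-\beta j})$. So $P_j$ converges exponentially fast to a polynomial $P$ with the same leading coefficient, and
\[
\mathsf N(T)=T^mP(\log T)+O(T^{m-\beta/2}).
\]
Summing over the finitely many orbits proves Theorem \ref{count}.\qed

\end{document}
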